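\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{hypothesis}[thm]{Hypothesis}

\newcommand{\K}{\mathbf{K}}
\newcommand{\lea}{\le_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\EM}{\operatorname{EM}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bz}{\bar{z}}
\newcommand{\hanf}[1]{\beth_{\left(2^{#1}\right)^+}}

\title[Morley's theorem for AECs admitting intersections]{Morley's theorem for abstract elementary classes admitting intersections}
\author{Claude}
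\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the following in ZFC.

\begin{thm}\label{main-thm}
Let $\K$ be an abstract elementary class (AEC) that admits intersections and has arbitrarily large models. If $\K$ is categorical in \emph{some} $\lambda > \LS(\K)$, then there is $\chi < \hanf{\LS(\K)}$ such that $\K$ is categorical in \emph{every} $\mu \ge \min(\lambda, \chi)$.
\end{thm}

So in these classes categoricity goes up from any cardinal above the L\"owenheim--Skolem number. Amalgamation, no maximal models and tameness are not assumed: we derive them for the models of cardinality at least $\lambda$. In particular:

\begin{cor}\label{main-cor}
Shelah's categoricity conjecture, with its conjectured threshold $\hanf{\LS(\K)}$, holds for every AEC admitting intersections, and hence for every universal class.
\end{cor}

The threshold is optimal. For arbitrary AECs the theorem is false, and the corollary fails under the continuum hypothesis.
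\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}
By Morley's theorem \cite{morley}, a countable first-order theory is categorical either in all uncountable cardinals or in none. Much of the theory of abstract elementary classes (AECs) grew out of the search for an analog. For an AEC $\K$, put
\[
H_1 := \hanf{\LS(\K)}.
\]
\emph{Shelah's categoricity conjecture} says that categoricity in one cardinal $\lambda \ge H_1$ implies categoricity in all cardinals $\mu \ge H_1$. Its \emph{eventual} form replaces $H_1$ by an unspecified cardinal depending on $\LS(\K)$. See \cite[Chapter N, \S 4]{shelahbook}.

Two recent preprints of OpenAI separate these statements. The eventual form is a theorem of ZFC \cite{oai-eventual}. The form with threshold $H_1$ fails under the continuum hypothesis \cite{oai-ch}. The literal analog of Morley's theorem has long been known to fail: by Hart and Shelah \cite{hs, bk}, an AEC with $\LS(\K) = \aleph_0$ and arbitrarily large models can be categorical in $\aleph_1$ and in no larger cardinal.

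We show that a single algebraic condition excludes both kinds of counterexample. An AEC \emph{admits intersections} \cite{bs} if every nonempty subset of a model is contained in a smallest strong submodel. Universal classes admit intersections. So do the multiuniversal classes of \cite{abv}, such as the algebraically closed fields, and Zilber's quasiminimal classes \cite{zilber}. The condition gives no amalgamation or compactness; Baldwin and Shelah introduced it while constructing classes that are not tame. Theorem \ref{main-thm} says that for these classes the upward half of Morley's theorem holds with no threshold at all, and the downward half holds down to $H_1$.

\subsection{Earlier work}
Our starting point is Vasey's theorem \cite{vasey-sat} that, in an AEC with amalgamation and no maximal models, the model in a categoricity cardinal $\lambda > \LS(\K)$ is saturated even if $\lambda$ is singular. Building on it, Vasey \cite{vasey-spectrum} determined the categoricity spectra of AECs with amalgamation and arbitrarily large models, assuming $2^\mu < 2^{\mu^+}$ for all $\mu$; see also \cite{sv}.

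Without amalgamation, the case of universal classes has received the most attention. Vasey \cite{vasey-u1, vasey-u2} proved the conjecture for them with the threshold $\beth_{H_1}$. In \cite[\S 5.3]{vasey-sat} he lowered it to $\beth_{\beth_5(\LS(\K))}$ for universal classes with no maximal models. Ackerman, Boney and Vasey \cite{abv} extended the eventual conjecture to multiuniversal classes.

The closest result to ours is due to Hyttinen and Kangas \cite{hk}. They treat universal classes with arbitrarily large models that are categorical in a \emph{regular} $\lambda > \LS(\K)^+$. They transfer categoricity upward, and downward to $\hanf{\LS(\K)^+}$, and they describe the large models. Theorem \ref{main-thm} allows every $\lambda > \LS(\K)$ and reaches the conjectured threshold, so it goes further already for universal classes.

The passage from universal classes to all classes admitting intersections raises a separate difficulty. In a universal class, Galois types are quantifier-free types, and an isomorphism is determined by its values on generators. Both properties can fail in our setting, so isomorphisms between small submodels need not fit together. We also have to deal with small submodels over which amalgamation fails.

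\subsection{Description of the proof}
The outline is that of Baldwin and Lachlan \cite{bl}: find a minimal type, and show that a model is determined by the size of a basis.

Call an infinite set \emph{symmetric} if any two of its elements have the same Galois type over the closure of all the others. Lemma \ref{ext-lem} shows that an isomorphism between the closures of two symmetric sets extends to the closures of larger symmetric sets. Its main step, conjugating an automorphism by a map that trades a spare point for a new one, is adapted from the proof of excellence for quasiminimal structures by Bays, Hart, Hyttinen, Kes\"al\"a and Kirby \cite{bhhkk}; see also \cite{haykazyan}. By working with germs of isomorphisms, we do without their countability and homogeneity hypotheses.

As in \cite{hk}, the closure of a sequence of $\lambda$ indiscernibles must be the model of cardinality $\lambda$. The sequence turns out to be symmetric. From this we get a version of Vasey's saturation theorem that does not use amalgamation (Theorem \ref{sat-thm}). Saturation yields a minimal type whose realizations generate every large model, and this gives the upward transfer.

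For the downward transfer, the problem is that a model of cardinality $H_1$ is not known to have any large extension. We find in it a countable sequence that is end-homogeneous over a submodel $D$. We then apply the Hanf number to stretch $D$ while keeping the sequence fixed. This shows that the finite tuples of the model, over a tail of the sequence, look like tuples in the model of cardinality $\lambda$. The classification by bases needs nothing more.

\subsection{Other applications}
Section \ref{app-sec} describes the possible categoricity spectra. It also shows that amalgamation, no maximal models and tameness hold from the categoricity cardinal on, and that the hypotheses and the bound of Theorem \ref{main-thm} are sharp.

\subsection{Notes}
We use only the basic theory of AECs, Ehrenfeucht--Mostowski models and the Hanf number; see \cite{baldwin}. None of the categoricity transfers mentioned above is used.

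\section{Symmetric sets}

Throughout, $\K$ is an AEC and $\kappa := \LS(\K)$. We identify a model with its universe. The tuples $\ba, \bb, \bc$ are finite. We sometimes write $AB$ for $A \cup B$, and $A\ba$ for the union of $A$ with the entries of $\ba$.

\begin{defin}[\cite{bs}]
For $N \in \K$ and a nonempty $A \subseteq N$, let
\[
\cl^N(A) := \bigcap \{M : A \subseteq M \lea N\}.
\]
$\K$ \emph{admits intersections} if $\cl^N(A) \lea N$ for all such $N$ and $A$. We put $\cl^N(\emptyset) := \emptyset$. A set of the form $\cl^N(A)$ is \emph{closed}. It is \emph{countably generated} if $A$ can be taken countable.
\end{defin}

\emph{Until the end of Section \ref{down-sec}, $\K$ admits intersections.} The following properties are direct consequences of the AEC axioms; see \cite[\S 2]{vasey-u1}. We use them freely, and usually omit the superscript $N$.

\begin{fact}\
\begin{enumerate}
\item If $f : M \to N$ is a $\K$-embedding and $A \subseteq M$, then $f[\cl^M(A)] = \cl^N(f[A])$.
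\item $\cl(A)$ is the union of the closures of the finite subsets of $A$.
\item $|\cl(A)| \le |A| + \kappa$.
\end{enumerate}
\end{fact}

\begin{defin}
Suppose that $\cl^N(A) = \cl^{N'}(A)$ as structures. For $\ba$ in $N$ and $\bb$ in $N'$, write $\ba \equiv_A \bb$ if some isomorphism from $\cl^N(A\ba)$ onto $\cl^{N'}(A\bb)$ is the identity on $\cl(A)$ and sends $\ba$ to $\bb$. The class of $\ba$ under this equivalence relation is its \emph{type over $A$}.
\end{defin}

Note that all of $\cl(A)$ is fixed pointwise. By restricting the isomorphism, $\ba \equiv_A \bb$ implies $\ba \equiv_{A'} \bb$ for every $A' \subseteq \cl(A)$. Over a model, these types are the usual Galois types \cite[\S 1]{bs}.

\begin{defin}
Let $A, X \subseteq N \in \K$, with $X$ infinite.
\begin{enumerate}
\item $X$ is \emph{symmetric over $A$} if $x \equiv_{A \cup (X \setminus \{x,y\})} y$ for all distinct $x, y \in X$.
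\item Let $Z \subseteq X$ be infinite. $X$ is \emph{$Z$-symmetric over $A$} if $x \equiv_{AY} y$ for all distinct $x, y \in X$ and all $Y \subseteq X \setminus \{x,y\}$ such that $Y \setminus Z$ is finite.
\end{enumerate}
We omit $A$ when it is empty.
\end{defin}

A symmetric set is $Z$-symmetric for each of its infinite subsets $Z$. The converse is part of Corollary \ref{sym-cor}.

\begin{remark}\label{subset-rmk}
If $X$ is symmetric over $A$ and $Y \subseteq X$ is infinite, then $Y$ is symmetric over every subset of $\cl(A \cup (X \setminus Y))$.
\end{remark}

The next lemma takes the place of amalgamation and tameness in all that follows.

\begin{lem}[Extension lemma]\label{ext-lem}
Let $A, X \subseteq N$ and $A', X' \subseteq N'$. Let $\pi : X \to X'$ be a bijection, and let $Z \subseteq X_0 \subseteq X$ with $Z$ infinite. Assume that $X$ is $Z$-symmetric over $A$ and that $X'$ is $\pi[Z]$-symmetric over $A'$. Let
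\[
f : \cl^N(A \cup X_0) \cong \cl^{N'}(A' \cup \pi[X_0])
\]
satisfy $f[A] = A'$ and $f \rest X_0 = \pi \rest X_0$.
\begin{enumerate}
\item\label{ext-1} There is an isomorphism $g : \cl^N(AX) \cong \cl^{N'}(A'X')$ extending $f$ and $\pi$.
\item\label{ext-2} Suppose in addition that $N = N'$, that $\pi$ is the identity, and that $X$ is $Z$-symmetric over $A \cup A'$. If $A_0 \subseteq A \cap A'$ and $f$ is the identity on $\cl(A_0X_0)$, then $g$ can be chosen to be the identity on $\cl(A_0X)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $Y \subseteq X$, write $[Y] := \cl^N(A \cup Y)$ and $[Y]' := \cl^{N'}(A' \cup \pi[Y])$. The letters $u, v$ denote finite subsets of $X$, and $W$ denotes a cofinite subset of $Z$.

A \emph{$u$-map} is an isomorphism $h : [uW] \cong [uW]'$, for some $W$, that agrees with $f$ on $A$ and with $\pi$ on $u \cup W$. Such an $h$ maps $[Y]$ onto $[Y]'$ for every $Y \subseteq u \cup W$. Two maps \emph{agree near $v$} if they are defined and equal on $[vW]$ for some $W$.

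We build $u$-maps $h_u$ such that $h_u$ and $h_v$ agree near $v$ whenever $v \subseteq u$. For $u \subseteq X_0$ we take $h_u := f \rest [uZ]$. This is enough: the isomorphisms $h_u \rest [u] : [u] \cong [u]'$ form a directed system, and their union is the required $g$.

The remaining $h_u$ are built by induction on $|u|$. Write $u = \{x_1, \ldots, x_n\}$, where $n \ge 1$, and $u_j := u \setminus \{x_j\}$. For $1 \le k \le n$ we find a $u$-map $h^k$ that agrees with $h_{u_j}$ near $u_j$ for all $j \le k$. Every proper subset of $u$ lies in some $u_j$, so $h_u := h^n$ will be as required.

\underline{The case $k = 1$}. Choose $W$ disjoint from $u$ such that $h_{u_1}$ is defined on $[u_1W]$. Pick $z \in W$ and let $W' := W \setminus \{z\}$. By $Z$-symmetry, there is $t : [u_1W] \cong [uW']$ that is the identity on $[u_1W']$ and sends $z$ to $x_1$. Likewise there is $t' : [u_1W]' \cong [uW']'$ that is the identity on $[u_1W']'$ and sends $\pi(z)$ to $\pi(x_1)$. Then
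\[
h^1 := t' \circ h_{u_1} \circ t^{-1}
\]
is a $u$-map, and it agrees with $h_{u_1}$ on $[u_1W']$.

\underline{From $k$ to $k+1$}. Let $v := u_{k+1}$. For $j \le k$, both $h^k$ and $h_v$ agree with $h_{u_j \cap v}$ near $u_j \cap v$. So we can choose $W$ disjoint from $u$ such that $h^k$ is defined on $[uW]$, $h_v$ is defined on $[vW]$, and the two maps agree on $[(u_j \cap v)W]$ for every $j \le k$. Let
\[
\sigma := (h^k)^{-1} \circ (h_v \rest [vW]).
\]
This is an automorphism of $[vW]$. It fixes $A \cup v \cup W$ pointwise, and it is the identity on $[(u_j \cap v)W]$ for every $j \le k$.

Pick $z \in W$ and let $W' := W \setminus \{z\}$. Take $t : [vW] \cong [uW']$ that is the identity on $[vW']$ and sends $z$ to $x_{k+1}$. Put $\rho := t \circ \sigma \circ t^{-1}$. This is an automorphism of $[uW']$ fixing $A \cup u \cup W'$ pointwise. Moreover:
\begin{itemize}
\item $\rho$ agrees with $\sigma$ on $[vW']$, because $\sigma$ preserves this set and $t$ is the identity on it.
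\item For $j \le k$, $\rho$ is the identity on $[u_jW']$, because this set is the image under $t$ of $[(u_j \cap v)W]$.
\end{itemize}
So $h^{k+1} := h^k \circ \rho$ is a $u$-map that agrees with $h_v$ on $[vW']$, and with $h^k$ on $[u_jW']$ for $j \le k$. This proves (\ref{ext-1}).

For (\ref{ext-2}), add to the definition of a $u$-map that it is the identity on $\cl(A_0uW)$. The restrictions of $f$ have this property. In the case $k = 1$, take $t$ and $t'$ to be restrictions of one isomorphism witnessing $z \equiv_{AA'u_1W'} x_1$. They then induce the same map from $\cl(A_0u_1W)$ onto $\cl(A_0uW')$, so $h^1$ is the identity on $\cl(A_0uW')$. In the step from $k$ to $k+1$, $\sigma$ is the identity on $\cl(A_0vW)$. Hence $\rho$ and $h^{k+1}$ are the identity on $\cl(A_0uW')$.
\end{proof}

\begin{cor}\label{sym-cor}
Let $A, X \subseteq N \in \K$, and let $Z \subseteq X$ be infinite.
\begin{enumerate}
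\item\label{sym-raw} If $X$ is $Z$-symmetric over $A\ba\bb$ and $\ba \equiv_{AZ} \bb$, then $\ba \equiv_{AX} \bb$.
\item\label{sym-upgrade} If $X$ is $Z$-symmetric over $A$, then $X$ is symmetric over $A$.
\item\label{sym-stat} Let $X$ be symmetric over $A$, and let $Z \subseteq Y \subseteq X$. If $\ba, \bb$ lie in $\cl(A \cup Z \cup (X \setminus Y))$ and $\ba \equiv_{AZ} \bb$, then $\ba \equiv_{AY} \bb$.
\item\label{sym-perm} Let $X$ be symmetric over $A$. Every permutation of $X$ that fixes $Z$ pointwise extends to an automorphism of $\cl(AX)$ that is the identity on $\cl(AZ)$.
\end{enumerate}
\end{cor}
\begin{proof}\
\begin{enumerate}
\item Apply Lemma \ref{ext-lem}(\ref{ext-2}) with $A\ba$, $A\bb$, $A$, $Z$ in the roles of $A$, $A'$, $A_0$, $X_0$.
\item Let $x, y \in X$ be distinct, and let $Z_1 := Z \setminus \{x,y\}$. Then $X \setminus \{x,y\}$ is $Z_1$-symmetric over $A \cup \{x,y\}$, and $x \equiv_{AZ_1} y$. Apply (\ref{sym-raw}).
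\item Choose a finite $w \subseteq Z$ such that $\ba, \bb$ lie in $\cl(A \cup w \cup (X \setminus Y))$. By Remark \ref{subset-rmk}, $Y \setminus w$ is symmetric over $Aw\ba\bb$. Apply (\ref{sym-raw}) to $Aw$, $Z \setminus w$ and $Y \setminus w$.
\item Apply Lemma \ref{ext-lem}(\ref{ext-1}) to the identity map on $\cl(AZ)$. \qedhere
\end{enumerate}
\end{proof}

\section{Categoricity and saturation}

\begin{hypothesis}\label{hyp}
Until the end of Section \ref{down-sec}, $\K$ has arbitrarily large models and is categorical in a fixed $\lambda > \kappa$.
\end{hypothesis}

By Shelah's presentation theorem, $\K$ has an Ehrenfeucht--Mostowski blueprint in a vocabulary of cardinality at most $\kappa$; see \cite{baldwin}. Fix one. For a nonempty linear order $L$, let $\EM(L) \in \K$ be the reduct of the resulting model. It contains $L$, and its elements are the values of terms at tuples from $L$. An order embedding $L \to L'$ induces a $\K$-embedding $\EM(L) \to \EM(L')$ that respects the terms.

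The first lemma is Morley's counting argument \cite{morley}.

\begin{lem}\label{few-types}
If $A \subseteq M \in \K_\lambda$, then $M$ realizes at most $|A| + \kappa$ types of finite tuples over $A$.
\end{lem}
\begin{proof}
By categoricity we may take $M = \EM(\lambda)$. Choose a nonempty $S \subseteq \lambda$ with $|S| \le |A| + \kappa$ and $A \subseteq \EM(S)$. Suppose that two tuples are given by the same terms, evaluated at increasing tuples that occupy the same positions relative to $S$. The corresponding order isomorphism over $S$ shows that they have the same type over $\EM(S)$. As $\lambda$ is well-ordered, there are at most $|S| + \aleph_0$ positions.
\end{proof}

A \emph{symmetric generating set} of $M$ is a symmetric set $I \subseteq M$ with $M = \cl(I)$. If $M \in \K_\lambda$, such a set has cardinality $\lambda$.

\begin{lem}\label{gen-set}
Every $M \in \K_\lambda$ has a symmetric generating set.
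\end{lem}
\begin{proof}
There is a linear order of cardinality at most $\kappa$ with more than $\kappa$ cuts. (Take the least $\nu$ with $2^\nu > \kappa$, and order the eventually zero sequences in ${}^{\nu}2$ lexicographically.) Replace each of its points by a copy of $\mathbb{Q}$, and add a copy of $\mathbb{Q}$ at both ends. Call the result $S$. Extend $S$ to an order $L$ of cardinality $\lambda$ that has new points in $\kappa^+$ of the original cuts.

By Lemma \ref{few-types}, two points $x < y$ in different cuts satisfy $x \equiv_S y$ in $\EM(L)$. The set $S$ contains a copy of $\mathbb{Q}$ below $x$, one between $x$ and $y$, and one above $y$.

Now let $x' < y'$ be in $L$, and let $Y \subseteq L \setminus \{x', y'\}$ be countable. There is an order embedding of $Y \cup \{x', y'\}$ into $L$ that sends $Y$ into $S$, $x'$ to $x$, and $y'$ to $y$. It induces a $\K$-embedding, so $x' \equiv_Y y'$. Thus $L$ is $Z$-symmetric for any countably infinite $Z \subseteq L$. By Corollary \ref{sym-cor}(\ref{sym-upgrade}), $L$ is symmetric. Finally $\cl(L) \in \K_\lambda$, so $\cl(L) \cong M$.
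\end{proof}

We can now prove the analog of the main theorem of \cite{vasey-sat}. As there, $\lambda$ may be singular.

\begin{thm}\label{sat-thm}
Let $M \lea N$ with $M \in \K_\lambda$, and let $A \subseteq M$ with $|A| < \lambda$. For every $\ba$ in $N$ there is $\bb$ in $M$ with $\bb \equiv_A \ba$.
\end{thm}
\begin{proof}
Say that $A \subseteq M'$ is \emph{settled in $M'$} if every type of a finite tuple over $A$ that is realized in an extension of $M'$ is realized in $M'$. This property passes to subsets of $\cl(A)$ and to extensions of $M'$.

If $A \subseteq M' \in \K_\lambda$ and $|A| < \lambda$, then $A$ is settled in some extension of $M'$ in $\K_\lambda$. Otherwise we could build an increasing continuous chain in $\K_\lambda$, of length $(|A| + \kappa)^+ \le \lambda$, that realizes a new type over $A$ at each step. Its union would contradict Lemma \ref{few-types}.

So we can build an increasing continuous chain $\seq{M_\alpha : \alpha < \lambda}$ in $\K_\lambda$, with enumerations $M_\alpha = \{m_{\alpha,\gamma} : \gamma < \lambda\}$, such that
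\[
A_\alpha := \{m_{\beta,\gamma} : \beta, \gamma \le \alpha\}
\]
is settled in $M_{\alpha+1}$. Let $M^*$ be the union of the chain. Then $M^* = \bigcup_{\alpha < \lambda} A_\alpha$, and every $A_\alpha$ is settled in $M^*$. Since $M \cong M^*$, it suffices to show that every $A \subseteq M^*$ with $|A| < \lambda$ is settled in $M^*$.

Let $I$ be a symmetric generating set of $M^*$, and let $\nu := |A| + \kappa$. Choose $I_0 \subseteq I$ with $|I_0| = \nu$ and $A \subseteq \cl(I_0)$. An increasing union of sets of cardinality less than $\nu$ has cardinality at most $\nu$. As $|I| = \lambda > \nu$, we get $|I \cap A_\alpha| \ge \nu$ for some $\alpha$. There is a permutation of $I$ that maps $I_0$ into $A_\alpha$ and moves at most $\nu$ points. By Corollary \ref{sym-cor}(\ref{sym-perm}), it extends to an automorphism of $M^*$. This automorphism maps $A$ into $\cl(A_\alpha)$, so $A$ is settled in $M^*$.
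\end{proof}

\section{The upward transfer}

In this section we fix $M \in \K_\lambda$ and a symmetric generating set $I$ of $M$. Let $v, v' \subseteq I$ be finite sets of the same size. By Corollary \ref{sym-cor}(\ref{sym-perm}), some automorphism of $M$ maps $v$ onto $v'$ and is the identity on $\cl(I \setminus (v \cup v'))$. We refer to applying it as \emph{moving $v$ to $v'$}.

\begin{lem}\label{sep-lem}
Let $I_0 \subseteq I$ be infinite.
\begin{enumerate}
\item\label{sep-1} If $I_0 \subseteq I_1 \subseteq I$ and $C$ is closed with $I_0 \subseteq C \subseteq \cl(I_1)$, then
\[
\cl(C \cup (I \setminus I_1)) \cap \cl(I_1) = C.
\]
\item\label{sep-2} For every $a \in M \setminus \cl(I_0)$ there is $k < \omega$ with the following property. For each $v \subseteq I \setminus I_0$ of size $k$, there is $a_v \in \cl(I_0v) \setminus \cl(I \setminus v)$ with $a_v \equiv_{I_0} a$.
\end{enumerate}
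\end{lem}
\begin{proof}\
\begin{enumerate}
\item Let $d$ be in the intersection. Choose $\bc$ in $C$ and a finite $v \subseteq I \setminus I_1$ with $d \in \cl(\bc v)$. Choose a finite $w \subseteq I_1$ such that $\bc$ and $d$ lie in $\cl(w)$. Moving $v$ to some $v' \subseteq I_0 \setminus w$ fixes $\bc$ and $d$. So $d \in \cl(\bc v') \subseteq C$.
\item Choose a finite $v_0 \subseteq I \setminus I_0$ with $a \in \cl(I_0v_0)$, and let $k := |v_0|$. Let $a_v$ be the image of $a$ when $v_0$ is moved to $v$. Then $a_v \equiv_{I_0} a$ and $a_v \in \cl(I_0v) \setminus \cl(I_0)$. Now apply (\ref{sep-1}) with $C = \cl(I_0)$ and $I_1 = I_0 \cup v$. \qedhere
\end{enumerate}
\end{proof}

\begin{lem}\label{min-lem}
There are a countably infinite $I_0 \subseteq I$ and $a \in M \setminus \cl(I_0)$ with the following property. For every countable $I_1$ with $I_0 \subseteq I_1 \subseteq I$, all $b \in M \setminus \cl(I_1)$ with $b \equiv_{I_0} a$ have the same type over $I_1$.
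\end{lem}
\begin{proof}
Suppose not. We build an increasing sequence of countably infinite sets $I_n \subseteq I$, and elements $a_n \in M \setminus \cl(I_n)$, such that:
\begin{enumerate}
\item\label{min-1} $a_{n+1} \equiv_{I_n} a_n$.
\item\label{min-2} No $b \in \cl(I_n \cup (I \setminus I_{n+1}))$ satisfies $b \equiv_{I_{n+1}} a_{n+1}$.
\end{enumerate}
Start with any $I_0$ and any $a_0 \notin \cl(I_0)$. Given $I_n$ and $a_n$, the failure of the lemma provides $I_{n+1}$ and two elements outside $\cl(I_{n+1})$ that have the type of $a_n$ over $I_n$ but different types over $I_{n+1}$. By Corollary \ref{sym-cor}(\ref{sym-stat}), at most one of these two types is realized in $\cl(I_n \cup (I \setminus I_{n+1}))$. So one of the two elements can serve as $a_{n+1}$.

Let $I_\omega := \bigcup_{n < \omega} I_n$. Choose $J \subseteq I \setminus I_\omega$ of cardinality $\lambda$ such that every $a_n$ lies in $\cl(I \setminus J)$. By (\ref{min-1}) and Corollary \ref{sym-cor}(\ref{sym-stat}), $a_n \equiv_{I_nJ} a_{n+1}$. This gives $\K$-embeddings
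\[
e_n : \cl(I_nJa_n) \to \cl(I_{n+1}Ja_{n+1})
\]
such that $e_n$ is the identity on $\cl(I_nJ)$ and $e_n(a_n) = a_{n+1}$.

Let $N$ be the direct limit of this system. The images of the models $\cl(I_nJ)$ form a chain of strong submodels of $N$, whose union is a copy of $\cl(I_\omega J)$. So we may assume that $\cl(I_\omega J) \lea N$ and that the $n$th limit map is the identity on $\cl(I_nJ)$. The common image $a_\omega \in N$ of the $a_n$ then satisfies $a_\omega \equiv_{I_n} a_n$ for all $n$.

The model $\cl(I_\omega J)$ has cardinality $\lambda$. By Theorem \ref{sat-thm}, it contains some $b \equiv_{I_\omega} a_\omega$. Choose $n$ with $b \in \cl(I_nJ)$. Since $J \subseteq I \setminus I_{n+1}$ and $b \equiv_{I_{n+1}} a_{n+1}$, this contradicts (\ref{min-2}).
\end{proof}

\begin{lem}\label{type-lem}
There are a countably infinite $I_0 \subseteq I$ and a type $p$ over $B := \cl(I_0)$, realized by an element of $M \setminus B$, whose set $P$ of realizations in $M$ has the following properties. Here $C$ ranges over the countably generated closed sets with $B \subseteq C \subseteq M$.
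\begin{enumerate}
\item\label{type-uq} (Uniqueness) All elements of $P \setminus C$ have the same type over $C$.
\item\label{type-gen} (Generation) Every $c \in M$ lies in $\cl(B \cup (P \cap \cl(Bc)))$.
\item\label{type-exch} (Exchange) If $a, b \in P$ and $a \in \cl(Cb) \setminus C$, then $b \in \cl(Ca)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I^-$ and $a^-$ be the set and the element given by Lemma \ref{min-lem}. Let $P^- := \{b \in M : b \equiv_{I^-} a^-\}$. Applying Lemma \ref{sep-lem}(\ref{sep-2}) to $\lambda$ pairwise disjoint sets $v$ shows that $|P^-| = \lambda$.

\underline{Claim 1}: If $C \supseteq I^-$ is closed and countably generated, then all elements of $P^- \setminus C$ have the same type over $C$.

\underline{Proof of Claim 1}: Choose a countable $I_1$ with $I^- \subseteq I_1 \subseteq I$ and $C \subseteq \cl(I_1)$. The model $M' := \cl(C \cup (I \setminus I_1))$ has cardinality $\lambda$. Let $b_1, b_2 \in P^- \setminus C$. By Theorem \ref{sat-thm}, there are $b_1', b_2' \in M'$ with $b_\ell' \equiv_C b_\ell$. These lie in $P^- \setminus C$. By Lemma \ref{sep-lem}(\ref{sep-1}), they lie outside $\cl(I_1)$. So $b_1' \equiv_{I_1} b_2'$ by Lemma \ref{min-lem}, and hence $b_1 \equiv_C b_2$. $\dagger_{\text{Claim 1}}$

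Choose a countable $I_0$ with $I^- \subseteq I_0 \subseteq I$ and $I_0 \setminus I^-$ infinite. Let $B := \cl(I_0)$.

\underline{Claim 2}: Every $c \in M$ lies in $\cl(B \cup (P^- \cap \cl(Bc)))$.

\underline{Proof of Claim 2}: The assertion depends only on the type of $c$ over $B$. The model $\cl(B \cup P^-)$ has cardinality $\lambda$, so by Theorem \ref{sat-thm} we may assume that it contains $c$. Say $c \in \cl(B\ba)$, with $\ba$ in $P^-$.

Choose a countable $I_1$ with $I_0 \subseteq I_1 \subseteq I$ and $c \in \cl(I_1)$. Let $J := I \setminus I_1$. By Theorem \ref{sat-thm} again, the type of $\ba$ over $Bc$ is realized in $\cl(BcJ)$. So we may assume that $\ba$ lies in $\cl(BcJ)$.

Take finite sets $w \subseteq I_0$ and $v \subseteq J$ such that $c \in \cl(w\ba)$ and $\ba$ lies in $\cl(wcv)$. Take a finite $w_1$ with $w \subseteq w_1 \subseteq I_1$ and $c \in \cl(w_1)$. Move $v$ to a subset of $I_0 \setminus (I^- \cup w_1)$. This fixes $\cl(I^-)$, $w$ and $c$. So the image $\ba'$ of $\ba$ lies in $P^- \cap \cl(Bc)$, and $c \in \cl(w\ba')$. $\dagger_{\text{Claim 2}}$

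By Claim 1, $P := P^- \setminus B$ is the set of realizations in $M$ of one type $p$ over $B$. The two claims give (\ref{type-uq}) and (\ref{type-gen}).

For (\ref{type-exch}), suppose that $b \notin \cl(Ca)$. Choose a countable $I_1$ with $I_0 \subseteq I_1 \subseteq I$ and $\cl(Ca) \subseteq \cl(I_1)$. By Lemma \ref{sep-lem}(\ref{sep-2}), there is $b' \in P$ that lies in $\cl(I_0 \cup (I \setminus I_1))$ but not in $\cl(I_1)$. By (\ref{type-uq}), $b' \equiv_{Ca} b$. So
\[
a \in \cl(Cb') \subseteq \cl(C \cup (I \setminus I_1)).
\]
Lemma \ref{sep-lem}(\ref{sep-1}) now gives $a \in C$, a contradiction.
\end{proof}

We now classify all models whose finite tuples look like those of $M$. They are not required to contain $M$, which will matter in the next section.

\begin{defin}
Let $I^* \subseteq I$ be countably infinite, and let $E := \cl^M(I^*)$. A model $N \in \K$ is \emph{$(M, I^*)$-admissible} if $E \lea N$ and, for every $\bc$ in $N$, the type of $\bc$ over $E$ is realized in $M$.
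\end{defin}

\begin{remark}\label{adm-rmk}
If $E \lea N \lea M$, then $N$ is $(M, I^*)$-admissible. By Theorem \ref{sat-thm}, the same holds if $M \lea N$.
\end{remark}

\begin{thm}\label{geom-thm}
Let $I^* \subseteq I$ be countably infinite, and let $E := \cl(I^*)$. There are $B \lea E$, a type $p$ over $B$, and a countably infinite set $Z \subseteq E$ of realizations of $p$, such that the following hold for every $(M, I^*)$-admissible $N$. Here $P^N$ is the set of realizations of $p$ in $N$.
\begin{enumerate}
\item\label{geom-1} The operator $Y \mapsto P^N \cap \cl(BY)$ is a pregeometry on $P^N$, and $Z$ is independent in it.
\item\label{geom-2} If $B \subseteq C \lea N$, then $C = \cl(B \cup (P^N \cap C))$.
\item\label{geom-3} Every independent set $X$ with $Z \subseteq X \subseteq P^N$ is symmetric over $B$.
\end{enumerate}
Consequently, any two $(M, I^*)$-admissible models of the same cardinality $\mu > \kappa$ are isomorphic.
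\end{thm}
\begin{proof}
Take $I_0$, $B$ and $p$ from Lemma \ref{type-lem}. By Corollary \ref{sym-cor}(\ref{sym-perm}), we may apply an automorphism permuting $I$ and assume that $I_0 \subseteq I^*$ and that $I^* \setminus I_0$ is infinite. Apply Lemma \ref{sep-lem}(\ref{sep-2}) to a realization of $p$ and to pairwise disjoint sets $v_n \subseteq I^* \setminus I_0$, for $n < \omega$. Let $Z := \{a_{v_n} : n < \omega\}$. No element of $Z$ lies in the closure of $B$ and the other elements.

Let $N$ be admissible. For each $\bc$ in $N$ there is a $\K$-embedding of $\cl(E\bc)$ into $M$ that is the identity on $E$. Such embeddings preserve closures and types over $B$. So the exchange property of Lemma \ref{type-lem} holds in $N$ over $C = \cl(BY)$ for every finite $Y \subseteq P^N$. By finite character, this gives (\ref{geom-1}). The generation property also passes to $N$, and gives (\ref{geom-2}).

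For (\ref{geom-3}), let $x, y \in X$ be distinct, and let $Y \subseteq X \setminus \{x,y\}$ with $Y \setminus Z$ finite. Since $Z \subseteq E$, we can embed $\cl(EYxy)$ into $M$ over $E$. The closed set $\cl(BY)$ is countably generated and contains neither $x$ nor $y$. So $x \equiv_{BY} y$ by the uniqueness property. Thus $X$ is $Z$-symmetric over $B$, and Corollary \ref{sym-cor}(\ref{sym-upgrade}) applies.

Finally, let $N$ and $N'$ be admissible of cardinality $\mu > \kappa$. Extend $Z$ to bases $X$ of $P^N$ and $X'$ of $P^{N'}$. By (\ref{geom-2}), $N = \cl(BX)$ and $N' = \cl(BX')$, so $|X| = |X'| = \mu$. Choose a bijection $X \to X'$ that fixes $Z$ pointwise. By (\ref{geom-3}) and Lemma \ref{ext-lem}, the identity on $\cl(BZ)$ extends to an isomorphism $N \cong N'$.
\end{proof}

\begin{cor}\label{up-cor}
$\K$ is categorical in every $\mu \ge \lambda$.
\end{cor}
\begin{proof}
There is a model of cardinality $\mu$, because $\K$ has arbitrarily large models. By categoricity in $\lambda$, every such model is isomorphic to an extension of $M$. Apply Remark \ref{adm-rmk} and Theorem \ref{geom-thm}.
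\end{proof}

\section{The downward transfer}\label{down-sec}

Recall that $H_1 = \hanf{\kappa}$. It is a strong limit cardinal of cofinality $(2^\kappa)^+$. We use the following standard consequence of the presentation theorem and the Hanf number for omitting types \cite[\S VII.5]{shelahfo}.

\begin{fact}\label{hanf-fact}
Let $\K'$ be an AEC with $\LS(\K') \le \kappa$. If $\K'$ has a model of cardinality at least $\nu$ for every $\nu < H_1$, then $\K'$ has arbitrarily large models.
\end{fact}

\begin{defin}
Let $D \lea N$. A sequence $\bz = \seq{z_n : n < \omega}$ of distinct elements of $N$ is \emph{end-homogeneous over $D$} if
\[
z_k \equiv_{D z_0 \ldots z_{n-1}} z_n \quad \text{whenever } n < k < \omega.
\]
\end{defin}

Over a large model, such a sequence is eventually part of a large symmetric set.

\begin{lem}\label{tail-lem}
Let $D \lea N$ with $|D| \ge \lambda$, and let $\bz$ be end-homogeneous over $D$. There are $m < \omega$ and a set $J \subseteq N$ of cardinality $\lambda$, disjoint from $\bz$, such that $\{z_n : m \le n < \omega\} \cup J$ is symmetric over $\{z_n : n < m\}$.
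\end{lem}
\begin{proof}
Choose $M \lea D$ of cardinality $\lambda$, a symmetric generating set of $M$, and a countably infinite subset $I^*$ of it. By Remark \ref{adm-rmk}, $N$ is $(M, I^*)$-admissible. Let $B$, $Z$ and $P := P^N$ be as in Theorem \ref{geom-thm}.

For $B \subseteq C \lea N$ and $c \in N$, let $d(c/C)$ be the dimension of $P \cap \cl(Cc)$ over $P \cap C$. It depends only on the type of $c$ over $C$. By Theorem \ref{geom-thm}(\ref{geom-2}), there is a finite $v \subseteq P$ with $\cl(Bc) = \cl(Bv)$, and $d(c/C)$ is the dimension of $v$ over $P \cap C$. So $d(c/C)$ is finite, and it does not increase when $C$ grows.

Let $D_n := \cl(Dz_0 \ldots z_{n-1})$. Then
\[
d(z_{n+1}/D_{n+1}) \le d(z_{n+1}/D_n) = d(z_n/D_n).
\]
Choose $m$ such that $d(z_n/D_n)$ has a constant value $r$ for $m \le n < \omega$. For these $n$ we also have $d(z_n/D_m) = r$, since $z_n \equiv_{D_m} z_m$.

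Let $X_0 \supseteq Z$ be a basis of $P \cap D_m$. Then $D_m = \cl(BX_0)$, so $|X_0| \ge \lambda$. For $m \le n < \omega$, let $v_n$ be a basis of $P \cap \cl(D_mz_n)$ over $X_0$. Thus $|v_n| = r$ and $\cl(D_mz_n) = \cl(D_mv_n)$. It follows that $\cl(D_nz_n) = \cl(D_nv_n)$, so $v_n$ has dimension $r$ over $P \cap D_n$. Hence $X_0$ and the sets $v_n$ are pairwise disjoint, and
\[
X := X_0 \cup \bigcup_{m \le n < \omega} v_n
\]
is independent. By Theorem \ref{geom-thm}(\ref{geom-3}), $X$ is symmetric over $B$.

Choose a countably infinite $Y \subseteq X_0$ such that $z_n \in \cl(BY)$ for $n < m$, and $z_n \in \cl(BYv_n)$ for $m \le n < \omega$. For $\omega \le \xi < \lambda$, choose pairwise disjoint sets $v_\xi \subseteq X_0 \setminus Y$ of size $r$. By Corollary \ref{sym-cor}(\ref{sym-perm}), some automorphism of $\cl(BX)$ is the identity on $\cl(BY)$ and maps $v_m$ onto $v_\xi$. Let $z_\xi$ be the image of $z_m$ under it. For all $\xi$ with $m \le \xi < \lambda$, we now have
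\[
z_\xi \in \cl(BYv_\xi) \quad \text{and} \quad z_\xi \equiv_{BY} z_m.
\]

Let $m \le \xi < \eta < \lambda$. By Corollary \ref{sym-cor}(\ref{sym-stat}), $z_\xi$ and $z_\eta$ have the same type over $B \cup (X \setminus (v_\xi \cup v_\eta))$. The closure of this set contains $z_\zeta$ for every $\zeta < \lambda$ other than $\xi$ and $\eta$.

This also shows that the $z_\xi$ are distinct. Indeed, if $\xi \ge m$ and $z_\xi = z_\zeta$ with $\zeta \neq \xi$, then $z_\eta = z_\xi$ for all $\eta \ge m$, whereas the $z_n$ are distinct. So $J := \{z_\xi : \omega \le \xi < \lambda\}$ is as required.
\end{proof}

The next lemma lets us apply this when $D$ is smaller than $H_1$.

\begin{lem}\label{stretch-lem}
There is a cardinal $\chi_0$ with $\kappa \le \chi_0 < H_1$ that has the following property. Let $D \lea N$ with $|D| \ge \chi_0$, let $\bz$ be end-homogeneous over $D$, and let $\bc$ be in $N$. Then there are $D' \lea N'$ such that $\cl^N(\bz\bc) \lea N'$, $|D'| \ge \lambda$, and $\bz$ is end-homogeneous over $D'$ in $N'$.
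\end{lem}
\begin{proof}
Consider a pair $(Q, \bz)$, where $Q \in \K$, $|Q| \le \kappa$, and $\bz$ is an $\omega$-sequence of distinct elements of $Q$. Let $\K^{Q,\bz}$ be the class of expansions of models $N \in \K$ by:
\begin{itemize}
\item Constants for the elements of $Q$, which define a $\K$-embedding of $Q$ into $N$. We identify $Q$ with its image.
\item A predicate for a model $D \lea N$ such that $N = \cl(DQ)$.
\item For $n < k < \omega$, the graph of an isomorphism that witnesses the relation $z_n \equiv_{Dz_0 \ldots z_{n-1}} z_k$.
\end{itemize}
Order this class by requiring both the substructure relation and $\lea$ between the reducts.

This is an AEC with L\"owenheim--Skolem number at most $\kappa$. It is closed under unions of chains by the finite character of $\cl$. Coherence and smoothness are inherited from $\K$. For the L\"owenheim--Skolem axiom, let $A \subseteq N$. Take $\theta$ large and $\mathfrak{B} \prec (H(\theta), \in)$ of cardinality $|A| + \kappa$, such that $A \cup (\kappa + 1) \subseteq \mathfrak{B}$ and both the expanded structure and the operator $\cl^N$ belong to $\mathfrak{B}$. Closures of finite sets have cardinality at most $\kappa$. So by finite character,
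\[
\cl(Y) \cap \mathfrak{B} = \cl(Y \cap \mathfrak{B})
\]
for every $Y \subseteq N$ in $\mathfrak{B}$. Hence $N \cap \mathfrak{B}$ is a strong submodel of $N$ in $\K^{Q,\bz}$.

If $\K^{Q,\bz}$ does not have arbitrarily large models, then by Fact \ref{hanf-fact} the cardinalities of its models are bounded below $H_1$. Up to isomorphism there are at most $2^\kappa$ pairs $(Q, \bz)$, and $H_1$ has cofinality $(2^\kappa)^+$. So there is $\chi_0$ with $\kappa \le \chi_0 < H_1$ that is strictly above all these bounds.

Given $D$, $N$, $\bz$, $\bc$ as in the statement, let $Q := \cl^N(\bz\bc)$. Then $\cl(DQ)$ expands to a member of $\K^{Q,\bz}$ of cardinality at least $\chi_0$. So $\K^{Q,\bz}$ has a member $N'$ of cardinality at least $\lambda$. Its predicate $D'$ has cardinality at least $\lambda$, since $N' = \cl(D'Q)$.
\end{proof}

\begin{thm}\label{down-thm}
There is $\chi < H_1$ such that $\K$ is categorical in every $\mu$ with $\chi \le \mu \le \lambda$.
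\end{thm}
\begin{proof}
Let $\chi_0$ be as in Lemma \ref{stretch-lem}, and let $\chi := (2^{\chi_0})^+$. Then $\kappa < \chi < H_1$.

\underline{Claim}: Let $N \in \K$ with $|N| \ge \chi$. There are $M \in \K_\lambda$, a symmetric generating set $I$ of $M$, and a countably infinite $I^* \subseteq I$, such that $N$ is $(M, I^*)$-admissible.

\underline{Proof of Claim}: Choose $D \lea N$ of cardinality $\chi_0$. Over a set of cardinality $\chi_0$ there are at most $2^{\chi_0}$ types. So we can choose decreasing sets $S_n \subseteq N$ of cardinality $\chi$, and elements $z_n \in S_n \setminus S_{n+1}$, such that all elements of $S_n$ have the same type over $Dz_0 \ldots z_{n-1}$. Then $\bz$ is end-homogeneous over $D$.

For each $\bc$ in $N$, apply Lemma \ref{stretch-lem} and then Lemma \ref{tail-lem}. We obtain a model $N_{\bc}$ with $\cl^N(\bz\bc) \lea N_{\bc}$, a number $m_{\bc}$, and a set $J_{\bc} \subseteq N_{\bc}$ of cardinality $\lambda$ disjoint from $\bz$, such that
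\[
\{z_n : n \ge m_{\bc}\} \cup J_{\bc} \text{ is symmetric over } \{z_n : n < m_{\bc}\} \text{ in } N_{\bc}.
\]
Write $N_\emptyset$, $m_\emptyset$, $J_\emptyset$ for the data of the empty tuple. Put
\[
I^* := \{z_n : n \ge m_\emptyset\}, \qquad I := I^* \cup J_\emptyset, \qquad M := \cl^{N_\emptyset}(I).
\]
Then $M \in \K_\lambda$, and $I$ is a symmetric generating set of $M$. The model $E := \cl(I^*)$ is the same in $N$, in $M$, and in each $N_{\bc}$.

Let $\bc$ be in $N$, and let $m := \max(m_\emptyset, m_{\bc})$. Split $I^*$ into $u := \{z_n : m_\emptyset \le n < m\}$ and $T := \{z_n : n \ge m\}$. By Remark \ref{subset-rmk}, $T \cup J_{\bc}$ is symmetric over $u$ in $N_{\bc}$, and $T \cup J_\emptyset$ is symmetric over $u$ in $M$. By Lemma \ref{ext-lem}, the identity on $E = \cl(uT)$ extends to an isomorphism
\[
\cl^{N_{\bc}}(I^* \cup J_{\bc}) \cong M.
\]
By Theorem \ref{sat-thm}, the model on the left realizes the type of $\bc$ over $E$. So $M$ realizes it too. $\dagger_{\text{Claim}}$

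Now let $\chi \le \mu \le \lambda$ and $N_1, N_2 \in \K_\mu$. For $\ell = 1, 2$, the claim gives $M_\ell$ and $I_\ell^*$ such that $N_\ell$ is $(M_\ell, I_\ell^*)$-admissible. By categoricity in $\lambda$, we may pass to isomorphic copies and assume that $M_1 = M_2 =: M$. Choose $N_0 \lea M$ of cardinality $\mu$ containing $I_1^* \cup I_2^*$. By Remark \ref{adm-rmk}, $N_0$ is $(M, I_\ell^*)$-admissible for both values of $\ell$. Two applications of Theorem \ref{geom-thm} give $N_1 \cong N_0 \cong N_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Combine Corollary \ref{up-cor} and Theorem \ref{down-thm}.
\end{proof}

\section{Applications}\label{app-sec}

\subsection{The categoricity spectrum}
The second part of the next result is Corollary \ref{main-cor}.

\begin{cor}
Let $\K$ be an AEC admitting intersections.
\begin{enumerate}
\item If $\K$ has arbitrarily large models, then the class of cardinals $\mu > \LS(\K)$ in which $\K$ is categorical is either empty or of the form $[\chi, \infty)$ with $\chi < H_1$.
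\item If $\K$ is categorical in some $\lambda \ge H_1$, then $\K$ is categorical in every $\mu \ge H_1$.
\end{enumerate}
\end{cor}
\begin{proof}
If the class in the first part is nonempty, apply Theorem \ref{main-thm} to its least element. In the second part, $\K$ has arbitrarily large models by Fact \ref{hanf-fact}, so the first part applies.
\end{proof}

Recall that a \emph{universal class} is a class of structures closed under isomorphisms, substructures and unions of chains. Ordered by the substructure relation, it is an AEC admitting intersections.

\begin{cor}
Let $\K$ be a universal class in a vocabulary of cardinality at most $\kappa$, where $\kappa$ is infinite. Suppose that $\K$ has arbitrarily large models and is categorical in some $\lambda > \kappa$. Then $\K$ is categorical in every $\mu \ge \min(\lambda, \hanf{\kappa})$. \qed
\end{cor}

\subsection{Amalgamation and tameness}
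The structural properties that categoricity transfers usually assume are consequences in our setting.

\begin{cor}
Let $\K$ be an AEC that admits intersections, has arbitrarily large models, and is categorical in $\lambda > \LS(\K)$. Let $M_0 \in \K$ have cardinality at least $\lambda$.
\begin{enumerate}
\item $M_0$ has a proper extension.
\item\label{ap-item} If $M_0 \lea N_1$ and $M_0 \lea N_2$, then one of $N_1$, $N_2$ embeds into the other over $M_0$. In particular, $\K_{\ge \lambda}$ has amalgamation.
\item Galois types of finite tuples over $M_0$ are determined by their restrictions to strong submodels of cardinality $\LS(\K)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Corollary \ref{up-cor}, $M_0$ is isomorphic to a strong submodel of any model of larger cardinality. This proves the first part.

For the other parts, choose $M \lea M_0$ of cardinality $\lambda$, and take $B$, $p$ and $Z$ from Theorem \ref{geom-thm}. By Remark \ref{adm-rmk}, that theorem applies to $M_0$ and to all its extensions. Let $X_0 \supseteq Z$ be a basis of $P^{M_0}$, so that $M_0 = \cl(BX_0)$.

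For (\ref{ap-item}), extend $X_0$ to bases $X_\ell$ of $P^{N_\ell}$. We may assume that $|X_1 \setminus X_0| \le |X_2 \setminus X_0|$. Take an injection $\pi : X_1 \to X_2$ that fixes $X_0$ pointwise. By Lemma \ref{ext-lem}, the identity on $M_0$ extends to an isomorphism from $N_1 = \cl(BX_1)$ onto $\cl(B \cup \pi[X_1]) \lea N_2$.

For the last part, by (\ref{ap-item}) we may assume that the two types are realized by $\ba$ and $\bb$ in one extension $N$. Extend $X_0$ to a basis $X$ of $P^N$. Choose a countably infinite $Y \subseteq X_0$ such that $\ba$ and $\bb$ lie in $\cl(B \cup Y \cup (X \setminus X_0))$. The model $\cl(BY) \lea M_0$ has cardinality at most $\LS(\K)$. If $\ba \equiv_{BY} \bb$, then $\ba \equiv_{M_0} \bb$ by Corollary \ref{sym-cor}(\ref{sym-stat}).
\end{proof}

\subsection{Sharpness}
Known examples show that each hypothesis of Theorem \ref{main-thm} is needed and that its bound cannot be lowered.

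\begin{remark}\
\begin{enumerate}
\item \emph{Intersections.} Without this hypothesis, the upward transfer fails in the Hart--Shelah examples \cite{hs, bk}. The downward transfer fails under the continuum hypothesis \cite{oai-ch}.
\item \emph{Arbitrarily large models.} Consider the well-orders of type at most $\kappa^+$, ordered by end extension. This AEC admits intersections, has L\"owenheim--Skolem number $\kappa$, and is categorical in $\kappa^+$. It has no larger models.
\item \emph{The inequality $\lambda > \LS(\K)$.} Consider the sets with a unary predicate, together with distinct constants naming countably infinitely many elements inside the predicate and countably infinitely many outside it. Now forget the constants but keep the named set as a second predicate, which is required to be the same in a model and in its strong extensions. Finally, restrict to the models in which the first predicate is contained in the second. This class admits intersections and is categorical in every uncountable cardinal, but not in $\aleph_0 = \LS(\K)$. So the spectrum above $\LS(\K)$ does not determine what happens at $\LS(\K)$, and Theorem \ref{main-thm} makes no claim about that cardinal.
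\item \emph{The bound $H_1$.} Let $\kappa \le \nu < \hanf{\kappa}$. By \cite[\S VII.5]{shelahfo}, there are a theory of cardinality $\kappa$ and a set of types such that the models omitting these types have bounded cardinality, and one of them has cardinality $\nu$. After Skolemization these models form a universal class. Take its disjoint union with the class of pure sets. The result is a universal class with L\"owenheim--Skolem number $\kappa$ that is categorical in all large cardinals but not in $\nu$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{BHH{\etalchar{+}}14}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ABV19]{abv}
N.~Ackerman, W.~Boney, and S.~Vasey, \emph{Categoricity in multiuniversal classes}, Annals of Pure and Applied Logic \textbf{170} (2019), 102712.

\bibitem[Bal09]{baldwin}
J.~T. Baldwin, \emph{Categoricity}, University Lecture Series, vol.~50, American Mathematical Society, 2009.

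\bibitem[BHHKK14]{bhhkk}
M.~Bays, B.~Hart, T.~Hyttinen, M.~Kes\"al\"a, and J.~Kirby, \emph{Quasiminimal structures and excellence}, Bulletin of the London Mathematical Society \textbf{46} (2014), 155--163.

\bibitem[BK09]{bk}
J.~T. Baldwin and A.~Kolesnikov, \emph{Categoricity, amalgamation, and tameness}, Israel Journal of Mathematics \textbf{170} (2009), 411--443.

\bibitem[BL71]{bl}
J.~T. Baldwin and A.~H. Lachlan, \emph{On strongly minimal sets}, Journal of Symbolic Logic \textbf{36} (1971), 79--96.

\bibitem[BS08]{bs}
J.~T. Baldwin and S.~Shelah, \emph{Examples of non-locality}, Journal of Symbolic Logic \textbf{73} (2008), 765--782.

\bibitem[Hay16]{haykazyan}
L.~Haykazyan, \emph{Categoricity in quasiminimal pregeometry classes}, Journal of Symbolic Logic \textbf{81} (2016), 56--64.

\bibitem[HK18]{hk}
T.~Hyttinen and K.~Kangas, \emph{Categoricity and universal classes}, Mathematical Logic Quarterly \textbf{64} (2018), 464--477.

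\bibitem[HS90]{hs}
B.~Hart and S.~Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi \in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0, \ldots, \aleph_{k-1}$}, Israel Journal of Mathematics \textbf{70} (1990), 219--235.

\bibitem[Mor65]{morley}
M.~Morley, \emph{Categoricity in power}, Transactions of the American Mathematical Society \textbf{114} (1965), 514--538.

\bibitem[Ope26a]{oai-ch}
OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Ope26b]{oai-eventual}
OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[She90]{shelahfo}
S.~Shelah, \emph{Classification theory and the number of non-isomorphic models}, second edition, North-Holland, 1990.

\bibitem[She09]{shelahbook}
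S.~Shelah, \emph{Classification theory for abstract elementary classes}, College Publications, 2009.

\bibitem[SV24]{sv}
S.~Shelah and S.~Vasey, \emph{Categoricity and multidimensional diagrams}, Journal of the European Mathematical Society \textbf{26} (2024), 2301--2372.

\bibitem[Vas17a]{vasey-sat}
S.~Vasey, \emph{Saturation and solvability in abstract elementary classes with amalgamation}, Archive for Mathematical Logic \textbf{56} (2017), 671--690.

\bibitem[Vas17b]{vasey-u1}
S.~Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: part I}, Annals of Pure and Applied Logic \textbf{168} (2017), 1609--1642.

\bibitem[Vas17c]{vasey-u2}
S.~Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: part II}, Selecta Mathematica \textbf{23} (2017), 1469--1506.

\bibitem[Vas19]{vasey-spectrum}
S.~Vasey, \emph{The categoricity spectrum of large abstract elementary classes}, Selecta Mathematica \textbf{25} (2019), article 65.

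\end{thebibliography}

\end{document}
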